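# The Limits of Hashing and Search Trees for the Earth Mover's Distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that hashing and search trees cannot give a constant approximation for nearest neighbor search under the Earth Mover's Distance (EMD). For sets of $s$ vectors, Jayaram, Waingarten and Zhang obtained approximation $\tilde O(\log s)$ by data-dependent locality-sensitive hashing (LSH). Existing lower bounds left open whether the approximation must grow with $s$ at all, once $\mathrm{poly}(s)$ overhead is allowed.

Over $\ell_1$, we determine the trade-off for search trees with query cost $\mathrm{poly}(s,d,\log n)$. The optimal size for approximation $c$ is $n^{(\log s)^{\Theta(1/c)}}$, so the best approximation in polynomial size is $\Theta(\log\log s)$. The same trade-off holds for asymmetric communication. With any strongly sublinear query cost, polynomial size still requires approximation $\Omega(\log\log\log s)$, and below that threshold every data-dependent LSH has exponent $1-o(1)$. The lower bounds are unconditional and allow randomization. They extend to $\ell_p$, $p\in[1,2]$, with $c^p$ in place of $c$.

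## 1 Introduction

A data structure for approximate nearest neighbor search stores $n$ points of a metric space. Given a query, it must quickly find a stored point that is at most $c$ times farther away than the closest one. We study this problem when each point is a multiset of $s$ vectors from a ground set $X\subset\mathbb R^d$, and the distance is
$$\mathsf{EMD}(x,y)=\min_{\pi:[s]\to[s]\text{ bijection}}\ \sum_{i=1}^s\|x_i-y_{\pi(i)}\|_p .$$
We denote this metric by $\mathsf{EMD}_s(X,\ell_p)$. Since a query consists of $sd$ numbers, factors of $\mathrm{poly}(s,d)$ in space and time are considered acceptable.

For $s=1$ and $p\in[1,2]$, every constant $c>1$ is achievable with polynomial space and query time $\mathrm{poly}(d,\log n)$ [IM98, KOR00]. For larger $s$, the first algorithms embedded EMD into $\ell_1$ [C02, IT03], which led to approximation $O(\log^2 s)$ [AIK08]. Jayaram, Waingarten and Zhang [JWZ24] reached $\tilde O(\log s)$ with space $n^{1+\epsilon}\mathrm{poly}(s,d)$ and query time $n^\epsilon\mathrm{poly}(s,d)$ by fitting the hash functions to the dataset. The natural goal of this line of work is an approximation that does not depend on $s$.

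The known barriers do not exclude this goal. The lower bounds for embeddings [KN06], sketches [AIK08], and LSH with constant collision probabilities [JWZ24] all use a quotient of the hypercube that has only $\mathrm{poly}(s)$ points. A table of size $\mathrm{poly}(s)$ answers every query on such a space exactly. Moreover, a data structure can afford collision probabilities as small as $1/\mathrm{poly}(s)$.

We show that the goal is out of reach for *search trees*. In this model (Definition 3), a query explores any number of branches of a data-dependent tree, and it may apply arbitrary tests at the nodes. The model contains decision trees and LSH data structures, including the one in [JWZ24].

**Theorem 1 (Main result, informal version of Theorems 11, 12 and 13).** *Let the ground distance be $\ell_1$.*

1. *For search trees of polynomial size and query cost $\mathrm{poly}(s,d,\log n)$, the optimal approximation is $\Theta(\log\log s)$. More generally, for $c$ between a large constant and a small multiple of $\log\log s$, the optimal size is $n^{(\log s)^{\Theta(1/c)}}$, up to $\mathrm{poly}(s)$ factors.*
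2. *For every constant $\epsilon>0$, search trees of polynomial size and query cost $n^{1-\epsilon}\mathrm{poly}(s,d)$ need approximation $\Omega(\log\log\log s)$.*

*For $\ell_p$ with $p\in(1,2]$, both lower bounds hold for $c^p$ in place of $c$.*

**Data-dependent LSH.** An LSH family with collision probabilities $p_1$ and $p_2$ gives query time about $n^\rho/p_1$, where $\rho=\log(1/p_1)/\log(1/p_2)$. Theorem 12 shows that $\rho\ge1-o(1)$ whenever $c^p=o(\log\log\log s)$. This holds for all $p_2$ between $2^{-\sqrt s/2}$ and $1/2$, with no restriction on the complexity of the hash functions.

**Communication and cell probes.** Suppose Alice holds the query, and Bob holds the dataset and sends at most $n^{1-\epsilon}$ bits. Then Alice must send $(\log s)^{\Omega(1/c)}\log n$ bits, and $(\log s)^{O(1/c)}\log n$ bits suffice. Hence every cell-probe data structure with $t$ probes and word size at most $n^{1-\epsilon}/t$ needs $n^{(\log s)^{\Omega(1/c)}/t}$ cells.

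**What remains open.** The lower bounds concern the stated models and do not cover all RAM data structures. For query cost $n^\epsilon$, the answer is only placed between $\log\log\log s$ and $\log\log s$. For $p>1$, the bounds in part 1 differ by the power $1/p$. The upper bound is included to show tightness within the models, and we do not analyze its running time.

### 1.1 Overview of Contributions and Techniques

**Step 1: Hiding pairs.** The hard dataset consists of independent random points, and the query is a random neighbor of one of them. We want the query to *hide* its neighbor: any $k$ bits of information about the query should give only $k/K$ bits about the neighbor. Singling out one of $n$ points then takes $K\log n$ bits, or a tree of size $n^K$. We express hiding as a hypercontractive inequality, which is preserved under products. EMD adds up over well-separated parts, so one small *gadget* can be repeated many times. The task is to find a gadget that hides well and still keeps independent points far apart.

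**Step 2: A gadget with $\log s=K^{O(c)}$.** In Hamming space these two goals conflict, since keeping only a $1/K$ fraction of a string moves it almost as far as resampling all of it. We change which moves are cheap.

> **Key Idea 1.** Index the coordinates of a string by the $J$-element subsets of $[w]$, where $w\approx KJ$. A move picks $i\in[w]$, keeps the coordinates that contain $i$, and resamples the rest. One move erases nearly everything, yet some coordinate survives any $J$ moves.

Over a moderately large alphabet, independent strings usually agree nowhere, so they are more than $J$ moves apart. To realize this distance as an EMD, we represent a string by the set of all its decompositions into $w$ moves, one of each type. A move changes one term of every decomposition. The sets have size $\exp(K^{O(J)})$, which gives part 1 of Theorem 1.

**Step 3: A gadget that resists many probes.** A query that explores $n^\epsilon$ branches can defeat the first gadget by guessing $i$ in several copies. For part 2 we use a pair in $\ell_\infty$ modeled on [ACP08], and prove that it hides in a much stronger sense. It must then be placed in EMD without making $s$ too large.

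> **Key Idea 2.** A unit step in $\ell_\infty$ can be simulated by flipping one value of a Boolean function. Optimal testing of Reed–Muller codes turns the number of required flips into a Hamming distance between syndromes, and there are few syndromes.

**Step 4: The matching upper bound.** Bob keeps weights on the dataset. Following the dichotomy of [JWZ24], either the query is far in Chamfer distance from a small set of ground points, or it can be moved onto that set. In the first case, a sketch of one vector makes progress. In the second case, the query is encoded by a distribution on $\mathrm{poly}(s)$ pairs of ground points, and Alice sends a sample from it. Among $t$ accuracy levels, there is one at which the sample costs only $O((\log s)^{1/t})$ times what Bob learns from it.

### 1.2 Other Related Work

**The $\ell_\infty$ norm.** The closest precedent is Indyk's $O(\log\log d)$-approximation for $\ell_\infty^d$ [I01], together with the matching communication and decision tree lower bound of Andoni, Croitoru and Pătrașcu [ACP08]. Randomized versions appear in [KP12, BK18]. Our second gadget borrows the doubly exponential distribution of [ACP08]. Our choice of accuracy level is a growth argument in the style of [I01].

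**Lower bound techniques.** Expansion and hypercontractivity are standard tools for near neighbor lower bounds [PTW10, OWZ14, ALRW17]. Limiting the description length of data-dependent hash functions is an idea from [AR16]. Our communication argument is a form of the richness method [MNSW98]. Rubinstein [R18] proved conditional hardness for approximations close to $1$, already for $s=1$.

**Geometry of EMD.** Khot and Naor [KN06] introduced cosets of codes as hard point sets for EMD. Kapralov and Panigrahy [KP12] derived cell-probe bounds from quotients of the hypercube. Bourgain [B86] showed that EMD over $\ell_1$ contains all finite metrics with bounded distortion; our application depends on the size of the sets. The link between locally testable codes and Hamming embeddings of Cayley graphs comes from [BGH+15, GVZ14].

## 2 Preliminaries

**Notation.** Random variables are in bold. Norms and expectations of functions are taken under the probability measure $\mu$ in context. A *density* is a function $f\ge0$ with $\mathbb Ef=1$, and $\mathrm{Ent}(f)=\mathbb E[f\ln f]$. By Jensen's inequality, every density satisfies
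$$\mathrm{Ent}(f)\le\tfrac1\lambda\ln\mathbb E f^{1+\lambda}\qquad(\lambda>0).\tag{1}$$
Relative entropy is written $\mathrm{KL}$ and measured in nats. Besides textbook inequalities, we use four published results.

**Fact 2.**

- **(a)** [RX16, Theorem 1] For $1<\kappa\le2$, we have $\|f\|_\kappa^2\ge(\mathbb Ef)^2+(\kappa-1)\|f-\mathbb Ef\|_\kappa^2$.
- **(b)** [BKS+10, Theorem 1] There is an absolute constant $\epsilon_*>0$ with the following property. If $F:\mathbb F_2^N\to\mathbb F_2$ has relative distance $\delta$ from the polynomials of degree at most $k$, then $F$ has odd sum on at least a $\min\{2^k\delta,\epsilon_*\}$ fraction of the affine subspaces of dimension $k+1$.
- **(c)** [Cs75] If $\nu$ minimizes $\mathrm{KL}(\cdot\|\xi)$ over a closed convex set of distributions, then $\mathrm{KL}(\sigma\|\xi)\ge\mathrm{KL}(\sigma\|\nu)+\mathrm{KL}(\nu\|\xi)$ for every $\sigma$ in that set.
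- **(d)** [HJMR10] Suppose Alice and Bob share randomness and know $\xi$, and Alice knows $\sigma$. Then Alice can convey a sample from $\sigma$ using $O(\mathrm{KL}(\sigma\|\xi)+1)$ bits in expectation.

## 3 Nearest Neighbors, Search Trees, and Communication

In the *$(c,r)$-near neighbor problem* there is a dataset $P=(x_1,\dots,x_n)$ and a query $q$. The query is *near* if some $x_i$ is within distance $r$ of it. It is *far* if no $x_i$ is within distance $cr$. For a near query, we must find a data point within distance $cr$.

**Definition 3 (Search tree).** An *$(S,T,b)$-search tree*, with $S,T,b\ge1$, has free access to a random string $\omega$ and works as follows.

- **Preprocessing.** From $P$ and $\omega$ it builds a rooted ordered tree with at most $S$ nodes. Each node has a label, which includes its number of children. A node may also hold one *candidate* $i\in[n]$.
- **Histories.** The *history* of a node lists the labels and child numbers on the path from the root, including the node's own label. For each $\omega$, at most $2^b$ histories occur over all datasets.
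- **Query.** The query visits the root. At each visited node it chooses any set of children to visit, as an arbitrary function of $q$, $\omega$ and that node's history.
- **Guarantees.** With probability at least $0.9$, a near query visits a node whose candidate is within distance $cr$. A far query visits at most $T$ nodes in expectation.

We call $S$ the *size* and $Tb$ the *query cost*.

For an LSH data structure, the root has one child per repetition. Labels describe the hash functions, and bucket lookups use two-level perfect hashing [FKS84]. The points of a final bucket become children holding candidates. In [JWZ24], a hash function is determined by random coins, a small sample of the data, and a few heavy buckets, so $b=\mathrm{poly}(s,d,\log n)$.

**Definition 4 (Protocol).** An *$[a,b]$-protocol*, with $a,b\ge1$, is a public-coin protocol in which Alice holds $q$ and sends at most $a$ bits, and Bob holds $P$ and sends at most $b$ bits. It accepts near queries and rejects far queries, each with probability at least $0.9$.

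A cell-probe structure with $S$ cells of $w$ bits and $t$ probes gives a $[t\lceil\log_2S\rceil+1,\,tw]$-protocol [MNSW98].

**Definition 5 (Data-dependent LSH [JWZ24]).** A random map $\mathbf h$ is *$(r,cr,p_1,p_2)$-sensitive for a distribution $\mu$* if two conditions hold. Any two points within distance $r$ collide with probability at least $p_1$. For every $x$, the probability that $\mathbf y\sim\mu$ is farther than $cr$ from $x$ and collides with $x$ is at most $p_2$.

## 4 Lower Bounds for EMD

### 4.1 Reduction to Small Gadgets

A *pair* consists of jointly distributed random variables $(\mathbf x,\mathbf y)$ in a finite set $V$, each with the same fully supported law $\mu$. Its noise operator is $\mathsf Nf(x)=\mathbb E[f(\mathbf y)\mid\mathbf x=x]$.

**Definition 6 (Hiding pairs and gadgets).** Let $K\ge2$ be an integer and let $0<\lambda\le K$. A pair is *$(K,\lambda)$-hiding* if
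$$\|\mathsf Nf\|_{1+\lambda}\le\|f\|_\kappa\quad\text{for all }f\ge0,\qquad\text{where }1-\frac1\kappa=\frac{\lambda}{K(1+\lambda)}.$$
A *gadget* is a pair together with a map $\phi$ from $V$ to the cosets of a linear code $\mathcal C\subset\mathbb F_2^{d_0}$. Its *size* is $\max\{|\mathcal C|,d_0\}$. Let $\mathrm{dist}(x,y)$ be the least Hamming distance between the cosets $\phi(x)$ and $\phi(y)$. The gadget has *gap* $G$ if, for some $\ell>0$:

- $\mathrm{dist}(\mathbf x,\mathbf y)\le\ell$ always;
- $\mathrm{dist}(\mathbf x,\mathbf x')\ge G\ell$ with probability at least $1/2$, for independent $\mathbf x,\mathbf x'\sim\mu$.

Since $\kappa\le1+\lambda$, the usual Minkowski argument shows that a tuple of independent copies of a $(K,\lambda)$-hiding pair is $(K,\lambda)$-hiding [O14, Chapter 10].

For a nonempty $A\subset V$, let $g_A=\mathsf N1_A/\mu(A)$. This is the density of $\mathbf x$ given $\mathbf y\in A$. Applying the definition to $1_A$ gives
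$$\mathbb E\,g_A^{1+\lambda}\le\mu(A)^{-\lambda/K}.\tag{2}$$

**Lemma 7 (Reduction to gadgets).** *Let $s$ be large, $m=\lfloor s^{2/3}\rfloor$, and $p\in[1,2]$. Given a gadget with gap $(5c)^p$ and size at most $s^{1/4}$, there are a threshold $r>0$ and a map from $V^m$ to $\mathsf{EMD}_s(\{0,1\}^s,\ell_p)$ with two properties. The two sides of the $m$-fold pair are always mapped within distance $r$. Two independent samples of $\mu^m$ are mapped within distance $cr$ with probability at most $e^{-m/8}$.*

**Proof.** We have $\mathsf{EMD}(\phi(x),\phi(y))=|\mathcal C|\,\mathrm{dist}(x,y)^{1/p}$. Indeed, no edge is cheaper than $\mathrm{dist}(x,y)^{1/p}$, and translation by a shortest difference is a perfect matching.

Map $(x_1,\dots,x_m)$ to the union of $m+1$ parts. Part $j\le m$ is $\phi(x_j)$, and part $m+1$ consists of $s-m|\mathcal C|$ copies of the zero vector. Append $m+1$ blocks of $d_0$ bits to every vector. In part $j$, block $j$ is all ones and the other blocks are zero. This uses $(m+2)d_0\le s$ coordinates, and we pad with zeros.

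Every edge between different parts is longer than every edge inside a part. In any matching, a part has equally many vectors leaving it on each side, and these can be rematched inside the part. So the EMD is the sum of the EMDs of the parts.

Put $r=m|\mathcal C|\ell^{1/p}$, which gives the first property. For independent samples, Hoeffding's inequality shows that at least $m/4$ copies have $\mathrm{dist}\ge(5c)^p\ell$, except with probability $e^{-m/8}$. The distance is then at least $5cr/4$. ∎

### 4.2 Three Ingredients

The first ingredient says that hiding pairs are hard. Draw $\mathbf P=(\mathbf x_1,\dots,\mathbf x_n)\sim\mu^n$. In the *null experiment*, the query $\mathbf q\sim\mu$ is independent of $\mathbf P$. In the *planted experiment*, $\mathbf i\in[n]$ is uniform, and $\mathbf q$ is drawn from the law of $\mathbf y$ given $\mathbf x=\mathbf x_{\mathbf i}$.

**Lemma 8.** *Fix a $(K,\lambda)$-hiding pair.*

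- **(a)** *Suppose Alice sends at most $a$ bits and Bob at most $b$ bits. Suppose they reject with probability at least $0.89$ in the null experiment and at most $0.1$ in the planted experiment. Then $n=O(b\,e^{4a/K})$.*
- **(b)** *Suppose a tree as in Definition 3, with size $S$ and $2^b$ histories, visits at most $T$ nodes on average in the null experiment. Suppose it visits a node holding $\mathbf i$ with probability at least $1/2$ in the planted experiment. Then $n\le b\,S^{1/K}(20T)^{1+1/\lambda}$.*

The other two ingredients are the gadgets. In both, $C\ge1$ is an absolute constant, $K\ge2$ is any integer, and $G\ge1$ is arbitrary.

**Lemma 9.** *There is a $(K,K^{-CG})$-hiding gadget with gap $G$ and size at most $\exp(K^{CG})$.*

**Lemma 10.** *There is a $(K,K)$-hiding gadget with gap $G$ and size at most $\exp\exp(K^{CG})$.*

### 4.3 Main Theorems

Let $\gamma=1/(50C)$. In both theorems, $s$ exceeds an absolute constant, $p\in[1,2]$, $c\ge1$, and $n\le2^{\sqrt s}$. The metric is $\mathsf{EMD}_s(\{0,1\}^s,\ell_p)$.

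**Theorem 11 (Few probes).** *Suppose $K=\lfloor(\ln s)^{\gamma/c^p}\rfloor\ge2$. There is an $r$ such that, for the $(c,r)$-near neighbor problem:*

- **(a)** *every $[a,b]$-protocol satisfies $a\ge\frac K4\big(\ln(n/b)-O(1)\big)$;*
- **(b)** *every $(S,T,b)$-search tree satisfies $n\le b\,S^{1/K}(40T)^{1+\sqrt{\ln s}}$.*

**Theorem 12 (Many probes).** *Suppose $K=\lfloor(\ln\ln s)^{\gamma/c^p}\rfloor\ge2$. There are an $r$ and a distribution $\mu^*$ such that:*

- **(a)** *every $(S,T,b)$-search tree for the $(c,r)$-near neighbor problem satisfies $n\le b\,S^{1/K}(40T)^{1+1/K}$;*
- **(b)** *every family that is $(r,cr,p_1,p_2)$-sensitive for $\mu^*$ satisfies $p_1\le(p_2+2^{-\sqrt s})^{(K-1)/(K+1)}$.*

To obtain the lower bounds in Theorem 1, take $n=\lfloor2^{\sqrt s}\rfloor$. If $Tb=\mathrm{poly}(s,\log n)$, Theorem 11(b) gives $S\ge n^{(1-o(1))K}$. If $Tb\le n^{1-\epsilon}\mathrm{poly}(s)$ and $S=\mathrm{poly}(n,s)$, Theorem 12(a) forces $K=O(1)$.

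**Proof of Theorems 11 and 12, assuming Lemmas 8–10.** Set $G=(5c)^p\le25c^p$. For Theorem 11 use Lemma 9, noting that $K^{CG}\le\sqrt{\ln s}$. For Theorem 12 use Lemma 10, noting that $K^{CG}\le\sqrt{\ln\ln s}$. In both cases the gadget has size at most $s^{1/4}$. Apply Lemma 7, and run the two experiments with the $m$-fold pair, which is hiding.

The null query is far except with probability $ne^{-m/8}\le0.01$, and the planted query is always near. So Lemma 8(a) gives Theorem 11(a).

For search trees we may assume $S\le n^K$, since otherwise the claims are trivial. As $K\le\ln s$, the null query visits on average at most $T+n^{K+1}e^{-m/8}\le2T$ nodes. The planted query is independent of each $\mathbf x_j$ with $j\ne\mathbf i$. So with probability at least $0.99$, the only valid candidate is $\mathbf i$, and the tree finds it with probability at least $0.89$. Lemma 8(b) now gives Theorems 11(b) and 12(a).

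For Theorem 12(b), let $\mu^*$ be the image of $\mu^m$, and put $\zeta=(K-1)/(K+1)$. Here $\kappa=1+1/K$ is conjugate to $1+K$. By Hölder's inequality, every $A\subset V^m$ satisfies
$$\Pr[\mathbf x,\mathbf y\in A]\le\|1_A\|_\kappa\|\mathsf N1_A\|_{1+K}\le\mu^m(A)^{1+\zeta}.$$
Sum over the buckets $A$ of $\mathbf h$ and apply Jensen's inequality:
$$p_1\le\mathbb E_{\mathbf h}\sum_A\mu^m(A)^{1+\zeta}\le\Big(\mathbb E_{\mathbf h}\sum_A\mu^m(A)^2\Big)^{\zeta}.$$
The last expectation is the collision probability of two independent samples. It is at most $p_2+e^{-m/8}\le p_2+2^{-\sqrt s}$. ∎

## 5 Ingredient 1: Hiding Pairs and Proof of Lemma 8

### 5.1 Protocols

Put $\ln\Lambda=4\big((a+5)/K+1\big)$. We assume $n\ge24\Lambda(b+6)$ and derive a contradiction, which proves part (a).

Fix the public coins. Each rejecting transcript corresponds to a rectangle $A\times B$ of queries and datasets. A dataset lies in at most $2^a$ of the sets $B$, and a query lies in at most $2^b$ of the sets $A$. So the rectangles with $\mu(A)<2^{-a-5}$ or $\mu^n(B)<2^{-b-5}$ have total null probability at most $1/16$.

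Consider any other rectangle. By (1) and (2), $\mathrm{Ent}(g_A)\le(a+5)/K$. Since $z\ln z\ge-1$,
$$\mathbb E\big[g_A1\{g_A>\Lambda\}\big]\le\frac{\mathrm{Ent}(g_A)+1}{\ln\Lambda}\le\frac14 .$$
Thus $h=g_A1\{g_A\le\Lambda\}$ takes values in $[0,\Lambda]$ and has mean at least $3/4$. By the Chernoff bound,
$$\Pr\Big[\frac1n\sum_ih(\mathbf x_i)<\frac12\Big]\le e^{-n/(24\Lambda)}\le\frac{\mu^n(B)}2 .$$
The planted probability of the rectangle is therefore
$$\mu(A)\,\mathbb E\Big[1_B(\mathbf P)\cdot\frac1n\sum_ig_A(\mathbf x_i)\Big]\ge\frac14\,\mu(A)\mu^n(B).$$
Sum over these rectangles and average over the coins. The planted experiment is rejected with probability at least $\frac14(0.89-\frac1{16})>0.1$, a contradiction. ∎

The proof used only the rectangle structure and the two counting bounds. It therefore applies to a single decision tree of any depth, with $2^a$ leaves and $2^b$ possible histories.

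### 5.2 Search Trees

Put $\Lambda=S^{1/K}(20T)^{1/\lambda}\ge1$, and fix $\omega$. Let $A_v$ be the set of queries that visit node $v$, and discard the nodes where it is empty. Call $x$ *heavy at $v$* if $g_{A_v}(x)>\Lambda$, and *light* otherwise. Every point is light at the root. So if the planted query reaches a node holding $\mathbf i$, one of two cases occurs.

**Case 1: $\mathbf x_{\mathbf i}$ is light at that node.** If $x$ is light at $v$, then $\Pr[\mathbf y\in A_v\mid\mathbf x=x]\le\Lambda\mu(A_v)$. Each node holds at most one candidate. Given $\mathbf P$, this case has probability at most $\frac\Lambda n\sum_v\mu(A_v)$.

**Case 2: $\mathbf x_{\mathbf i}$ is light at a visited node $v$ and heavy at a visited child of $v$.** Define
$$\psi_v(x)=1\{x\text{ is light at }v\}\cdot\Pr[\mathbf y\text{ visits a child of }v\text{ at which }x\text{ is heavy}\mid\mathbf x=x].$$
Given $\mathbf P$, this case has probability at most $\sum_v\frac1n\sum_i\psi_v(\mathbf x_i)$. We have $0\le\psi_v\le\Lambda\mu(A_v)$. Summing over the children $u$ of $v$ and using (2),
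$$\mathbb E_\mu\psi_v\le\sum_u\mu(A_u)\,\mathbb E\big[g_{A_u}1\{g_{A_u}>\Lambda\}\big]\le\Lambda^{-\lambda}\sum_u\mu(A_u)^{1-\lambda/K}.\tag{3}$$

The function $\psi_v$ and the set $A_v$ are determined by the history of $v$. So they range over at most $2^b$ possibilities that are fixed before $\mathbf P$ is drawn. If $\mathbf Z$ is a sum of independent $[0,1]$-valued variables, then $\mathbb Ee^{\mathbf Z}\le e^{2\mathbb E\mathbf Z}$, and hence $\Pr[\mathbf Z\ge2\mathbb E\mathbf Z+b+3]\le e^{-b-3}$. By a union bound, except with probability $0.05$ over $\mathbf P$, every node satisfies
$$\frac1n\sum_i\psi_v(\mathbf x_i)\le2\,\mathbb E_\mu\psi_v+\frac{(b+3)\Lambda\mu(A_v)}n .\tag{4}$$

**Combining the cases.** Since $\lambda\le K$, we have $z^{1-\lambda/K}\le S^{\lambda/K}(z+1/S)$ for all $z>0$. To see this, treat $z\ge1/S$ and $z<1/S$ separately. Also, $\sum_v\mu(A_v)$ has expectation at most $T$ over $\omega$ and $\mathbf P$. So $\sum_u\mu(A_u)^{1-\lambda/K}$, taken over all nodes, has expectation at most $2TS^{\lambda/K}$. Case 1, (3) and (4) give
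$$\frac12\le0.05+4TS^{\lambda/K}\Lambda^{-\lambda}+\frac{(b+4)\Lambda T}n=0.25+\frac{(b+4)\Lambda T}{n}.$$
Hence $n\le4(b+4)\Lambda T\le20\,bT\Lambda$, which is part (b). ∎

## 6 Ingredient 2: The Subset Gadget and Proof of Lemma 9

Let $J=\lceil4G\rceil$ and $w=6KJ$. Let $\mathcal E$ be the family of $J$-element subsets of $[w]$, so that $|\mathcal E|\le(6eK)^J=K^{O(G)}$. Put $\Sigma=\mathbb F_2^h$ with $h=\lceil\log_2(2|\mathcal E|)\rceil$, and let $V=\Sigma^{\mathcal E}$. Then $\ln|V|=K^{O(G)}$.

**The pair.** Draw $\mathbf y\in V$ and $\mathbf j\in[w]$ uniformly. Set $\mathbf x_E=\mathbf y_E$ for every $E\in\mathcal E$ that contains $\mathbf j$. Draw all other coordinates of $\mathbf x$ independently and uniformly. Both marginals are uniform.

**The cosets.** For $j\in[w]$, define the subspace
$$U_j=\{u\in V:\ u_E=0\text{ for all }E\ni j\}.$$
Since $J<w$, these subspaces span $V$. By the Gilbert–Varshamov bound, there is a linear encoding $\mathrm{Enc}:V\to\mathbb F_2^\ell$ with $\ell=O(\log|V|)$ and minimum distance at least $\ell/4$. Let
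$$\phi(x)=\Big\{\big(\mathrm{Enc}(u_1),\dots,\mathrm{Enc}(u_w)\big):\ u_j\in U_j,\ \ u_1+\dots+u_w=x\Big\}.$$
These sets are cosets of $\mathcal C=\phi(0)$. We have $|\mathcal C|\le|V|^w$ and $d_0=w\ell$, so the size is $\exp(K^{O(G)})$.

**The gap.** Since $\mathbf x-\mathbf y\in U_{\mathbf j}$, changing one block turns a decomposition of $\mathbf y$ into one of $\mathbf x$. So $\mathrm{dist}(\mathbf x,\mathbf y)\le\ell$.

Now suppose $\mathrm{dist}(x,x')<J\ell/4$. Then $x-x'$ is a sum of elements from fewer than $J$ of the subspaces $U_j$. Some $E\in\mathcal E$ contains all their indices, and so $x_E=x'_E$. Independent uniform strings agree in some coordinate with probability at most $|\mathcal E|/2^h\le1/2$. The gap is therefore at least $J/4\ge G$.

**Hiding.** Take $C$ large enough that $\lambda=K^{-CG}\le1/\ln|V|$. By homogeneity, it suffices to consider a density $f$. Let $f_j$ be its conditional expectation given the coordinates $E\ni j$, so that $\mathsf Nf=\frac1w\sum_jf_j$. Each coordinate is kept by exactly $J$ values of $j$. Shearer's inequality [CGFS86] thus gives $\sum_j\mathrm{Ent}(f_j)\le J\,\mathrm{Ent}(f)$. By convexity,
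$$\mathrm{Ent}(\mathsf Nf)\le\frac Jw\,\mathrm{Ent}(f)=\frac{\mathrm{Ent}(f)}{6K}.$$

For $0\le z\le|V|$ we have
$$z^{1+\lambda}-1-(1+\lambda)(z-1)\le6\lambda\,(z\ln z-z+1).$$
Indeed, both sides vanish together with their first derivatives at $z=1$. Their second derivatives satisfy $\lambda(1+\lambda)z^{\lambda-1}\le6\lambda/z$, because $z^\lambda\le e$ and $\lambda\le1$.

The density $\mathsf Nf$ is at most $|V|$ everywhere. Substituting it for $z$ and averaging gives
$$\mathbb E(\mathsf Nf)^{1+\lambda}\le1+\lambda\,\mathrm{Ent}(f)/K.$$
Therefore
$$\ln\|\mathsf Nf\|_{1+\lambda}\le\frac{\lambda\,\mathrm{Ent}(f)}{K(1+\lambda)}=\Big(1-\frac1\kappa\Big)\mathrm{Ent}(f)\le\ln\|f\|_\kappa,$$
where the last step is (1). ∎

## 7 Ingredient 3: The Reed–Muller Gadget and Proof of Lemma 10

Let $\beta=\min\{1/4,\epsilon_*\}$. Let $D$ be the least integer with $\beta2^D\ge G$, and put $J=2^D-1=O(G)$.

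### 7.1 A Hiding Pair on a Path

Put $\theta=1/(K+1)$ and $B=2/\theta\ge6$. Let $\epsilon_j=\exp(-B^{j+1})$ for $j\in[J]$. Define a pair $(\mathbf u,\mathbf v)$ on $\{0,\dots,J\}$ as follows. Each of $(j,j-1)$ and $(j-1,j)$ has probability $\epsilon_j$, and $(0,0)$ has the remaining probability. The common marginal $\pi$ satisfies $\pi_0\ge1/2$, and $\epsilon_j\le\pi_j\le2\epsilon_j$ for $j\ge1$.

We show that this pair is $(K,K)$-hiding. Here $\kappa=1+1/K$, so $1/\kappa=1-\theta$. Fix functions $f$ and $g$, and write $\sigma_f=\|f-\mathbb Ef\|_\kappa$ and $\sigma_g=\|g-\mathbb Eg\|_\kappa$. We have $|f(j)-\mathbb Ef|\le\sigma_f\pi_j^{\theta-1}$ for every $j$. Hence $|f(j)-f(0)|\le2\sigma_f\pi_j^{\theta-1}$, and likewise for $g$. Subtracting $f(0)$ and $g(0)$ does not change the covariance, so
$$\mathrm{Cov}\big(f(\mathbf u),g(\mathbf v)\big)\le4\sigma_f\sigma_g\Big[2\sum_{j=1}^{J-1}\epsilon_{j+1}(\pi_j\pi_{j+1})^{\theta-1}+\Big(\sum_{j=1}^J\pi_j^\theta\Big)^2\Big].$$
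Since $\epsilon_{j+1}^\theta=\epsilon_j^2$, the $j$th term of the first sum is at most $\epsilon_j$. That sum is thus at most $2e^{-B^2}$. Since $\pi_j^\theta\le2e^{-2B^j}$, the second sum is at most $4e^{-2B}$. The covariance is therefore at most $80e^{-4B}\sigma_f\sigma_g\le(\kappa-1)\sigma_f\sigma_g$.

By Cauchy–Schwarz and Fact 2(a),
$$\mathbb E[f(\mathbf u)g(\mathbf v)]\le\mathbb Ef\,\mathbb Eg+(\kappa-1)\sigma_f\sigma_g\le\|f\|_\kappa\|g\|_\kappa .$$
By duality, $\|\mathsf Ng\|_{1+K}\le\|g\|_\kappa$, as required.

The pair $(\mathbf x,\mathbf y)$ of the gadget consists of $k=\lceil2/\epsilon_J\rceil$ independent copies of $(\mathbf u,\mathbf v)$. It lives on $V=\{0,\dots,J\}^k$, it is $(K,K)$-hiding, and it always satisfies $\|\mathbf x-\mathbf y\|_\infty\le1$. For independent $\mathbf x$ and $\mathbf x'$, some coordinate has $\mathbf x_i=J$ and $\mathbf x'_i=0$ with probability at least $1-(1-\epsilon_J/2)^k\ge1/2$.

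### 7.2 From $\ell_\infty$ to Cosets

Identify $\{0,\dots,J\}$ with $\mathbb F_2^D$. Put $N=kD$, and write points of $\mathbb F_2^N$ as $u=(u_1,\dots,u_k)$ with $u_i\in\mathbb F_2^D$. Let $\mathcal L$ be the set of all affine subspaces of codimension $D$, and let $d_0=|\mathcal L|$. The *syndrome* of $F:\mathbb F_2^N\to\mathbb F_2$ is
$$\mathrm{syn}(F)=\Big(\sum_{u\in L}F(u)\Big)_{L\in\mathcal L}\in\mathbb F_2^{d_0}.$$
Polynomials of degree at most $N-D-1$ have syndrome zero. The indicator $1_u$ of a single point has a syndrome of weight $\ell=2^{-D}d_0$.

For $i\in[k]$ and $j\in[J]$, let $L_{ij}=\{u:u_i=j\}\in\mathcal L$. Define
$$\phi(x)=\Big\{\mathrm{syn}(F):\ \sum_{u\in L_{ij}}F(u)=1\{j\le x_i\}\ \text{ for all }i\in[k],\,j\in[J]\Big\}.$$
The point with $u_i=j$ and all other blocks equal to $0$ lies in $L_{ij}$ and in no other $L_{i'j'}$. So the constraints can always be satisfied, and each $\phi(x)$ is a coset of $\mathcal C=\phi(0)$.

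**Near pairs.** Suppose $\|x-y\|_\infty\le1$. Let $u_i=\max\{x_i,y_i\}$ where $x_i\ne y_i$, and let $u_i=0$ elsewhere. Adding $1_u$ flips exactly the constraints in which $x$ and $y$ differ. Hence $\phi(y)=\phi(x)+\mathrm{syn}(1_u)$, and $\mathrm{dist}(x,y)\le\ell$.

**Far pairs.** Suppose $x_i=J$ and $x'_i=0$. Every difference between $\phi(x)$ and $\phi(x')$ has the form $\mathrm{syn}(F)$, where $F$ has odd sum on each of the disjoint sets $L_{i1},\dots,L_{iJ}$. So $F$ differs from every polynomial of degree at most $N-D-1$ in at least $J$ points. By Fact 2(b), $\mathrm{syn}(F)$ has weight at least
$$d_0\min\{2^{N-D-1}\cdot J2^{-N},\ \epsilon_*\}\ge\beta d_0=\beta2^D\ell\ge G\ell.$$

**Size.** The polynomials of degree at most $N-D-1$ have codimension $\sum_{i\le D}\binom Ni$ among all functions. So $\log_2|\mathcal C|\le(N+1)^D$. Also $\log_2d_0\le(N+1)D$. Since $\ln N=O(B^{J+1})=K^{O(G)}$, the size is at most $\exp\exp(K^{O(G)})$. ∎

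## 8 A Matching Upper Bound

**Theorem 13.** *Let $p\in[1,2]$, $r>0$ and $s,n,\Delta\ge2$, and let $t\in[s]$. The $(700t,r)$-near neighbor problem over $\mathsf{EMD}_s([\Delta]^d,\ell_p)$ has an $[a,b]$-protocol with*
$$a=O\big((\log s)^{1/t}\log n+\log s\big),\qquad b=\mathrm{poly}(s)\cdot d\log\Delta\cdot\log n.$$
*It also has a $(2^{a+1},\,a+1,\,O(a+b))$-search tree.*

Rescale so that $r=1$. By adding the same dummy vectors to all sets, assume $s\ge256$. We view multisets as counting measures. Then $\mathsf{EMD}(x,y)=\|x-y\|_{\mathsf T}$, where $\|\cdot\|_{\mathsf T}$ is the minimum-cost flow norm on signed measures of total mass zero.

We analyze a near query $q$, and fix $i^*$ with $\mathsf{EMD}(q,x_{i^*})\le1$. If a step is undefined on some other input, the players reject.

For $p\le2$, the ground metric embeds isometrically in $L_1$, so it is a nonnegative combination of cuts. Given a scale $\ell>0$, select each cut of weight $w$ independently with probability $1-e^{-w/\ell}$. In the resulting partition, $u$ and $v$ share a cell with probability $e^{-\|u-v\|_p/\ell}$. Giving each cell a random bit yields a *sketch bit at scale $\ell$*, in the style of [KOR00]. It differs on $u$ and $v$ with probability $\frac12(1-e^{-\|u-v\|_p/\ell})$.

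### 8.1 Initialization

Let $R_0=10s\ln(10s^2)$. Draw a partition at scale $10$, and map each set to its multiset of cells. By a union bound over the matched pairs, $q$ and $x_{i^*}$ have the same image with probability at least $0.9$.

If $\mathsf{EMD}(q,x)>R_0$, equal images require some pair at distance more than $10\ln(10s^2)$ to share a cell. This has probability at most $0.1$.

Alice hashes her image to one random bit, and sends $O(\log n)$ independent such bits. Bob replies with the data point $z$ that agrees with them best. With probability at least $0.99$, we have $\mathsf{EMD}(q,z)\le R_0$. We condition on this event.

The players now maintain a *center* $z\in P$ and a radius $R\ge\mathsf{EMD}(q,z)$, starting from $R=R_0$. Bob also maintains a distribution $\pi$ on $[n]$, initially uniform. They run the following round as long as $R>700t$. The *gain* of a round is the increase in $\ln\pi(i^*)$.

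### 8.2 Bob's Message

**A small set of ground points.** Bob builds a density net as in [CDG06]. For a ground point $u$, let $\varrho(u)$ be the least radius such that the sets $x_i$ meeting the closed ball of that radius around $u$ have total weight at least $1/s$. He scans the ground points by increasing $\varrho$, and keeps a point if its ball is disjoint from the balls kept so far.

Each $x_i$ meets at most $s$ disjoint balls, so at most $s^2$ points are kept. Every $u$ is within $2\varrho(u)$ of a kept point. Let $\Omega$ consist of the kept points and the vectors of $z$, and let $\delta(u)$ be the distance from $u$ to $\Omega$. Then for every $u$,
$$\pi\{i:\ x_i\text{ has a vector at distance less than }\delta(u)/2\text{ from }u\}<1/s.\tag{5}$$

**Encoding sets as distributions.** Let $M=|\Omega|^2\le4s^4$. For a distribution $\nu$ on $\Omega\times\Omega$, define
$$\Phi(\nu)=z+2R\sum_{u\ne v}\nu(u,v)\,\frac{1_u-1_v}{\|u-v\|_p},\qquad\mathcal B(x,\varrho)=\{\nu:\ \|\Phi(\nu)-x\|_{\mathsf T}\le\varrho\}.$$
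The sets $\mathcal B(x,\varrho)$ are compact and convex, and $\|\Phi(\nu)-\Phi(\nu')\|_{\mathsf T}\le2R\|\nu-\nu'\|_1$.

**Priors.** Put $\tau=1/800$ and $\epsilon=\tau/4$, and let $\hat\xi_0$ be the uniform distribution on $\Omega\times\Omega$. For $j\in[t]$, let $I_j$ be the set of $i$ with $\pi(i)>0$ and $\mathcal B(x_i,99+2j)\ne\emptyset$. Bob minimizes
$$\sum_{i\in I_j}\pi(i)\,\mathrm{KL}(\nu_{ij}\|\xi_j)+\epsilon\,\mathrm{KL}(\hat\xi_0\|\xi_j)$$
over all distributions $\xi_j$ and all $\nu_{ij}\in\mathcal B(x_i,99+2j)$. A minimum exists by compactness and lower semicontinuity.

At the minimum, each $\nu_{ij}$ minimizes $\mathrm{KL}(\cdot\|\xi_j)$ over its set. Also, $\xi_j$ is the weighted average of the $\nu_{ij}$ and $\hat\xi_0$. So, pointwise,
$$\xi_j\ge\frac\epsilon{2M}\qquad\text{and}\qquad\sum_{i\in I_j}\pi(i)\,\nu_{ij}\le(1+\epsilon)\,\xi_j.\tag{6}$$
Bob sends $\Omega$. For each $j\in[t]$, he also sends a distribution $\hat\xi_j$ within a factor $e^{\pm\epsilon}$ of $\xi_j$, which takes $\mathrm{poly}(s)$ bits.

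### 8.3 Alice's Message

Alice announces which of the following three cases applies.

**Case 1: $\sum_{u\in q}\delta(u)>100$.** Alice samples $\mathbf u\in q$ with probability proportional to $\delta(u)$. Let $\ell$ be the least power of two that is at least $\max\{\delta(\mathbf u),1/s\}$. Since $\delta(\mathbf u)\le R_0$, there are $O(\log s)$ possible values. She sends $\ell$ and $O(\log s)$ sketch bits of $\mathbf u$ at scale $\ell$.

Let $\mathbf Y$ be the set of $i$ such that some vector of $x_i$ differs from $\mathbf u$ in at most $8\%$ of these bits. If $\pi(\mathbf Y)>0$, Bob replaces $\pi$ by $\frac12\pi+\frac12\pi(\cdot\mid\mathbf Y)$.

Call $u$ *good* if $\delta(u)\ge1/s$ and its partner in an optimal matching to $x_{i^*}$ is within $\delta(u)/10$. The other vectors contribute at most $1+10$ to $\sum_u\delta(u)$. So $\mathbf u$ is good with probability at least $0.89$.

For a good $u$, each bit differs on its partner with probability at most $0.05$. On a vector at distance at least $\delta(u)/2\ge\ell/4$, each bit differs with probability more than $0.11$. Alice sends enough bits that each of these comparisons errs with probability at most $s^{-2}$. By (5), we then have $\mathbb E\,\pi(\mathbf Y)\le2/s$ for a good $u$.

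So with probability at least $0.89-s^{-2}-2s^{-1/2}\ge1/2$, both $i^*\in\mathbf Y$ and $\pi(\mathbf Y)\le s^{-1/2}$ hold. The gain is then at least $\frac12\ln s-\ln2$, and it is always at least $-\ln2$. The expected gain is at least $\frac18\ln s$, at a cost of $O(\log s)$ bits.

**Preparation for the other cases.** Suppose Case 1 does not apply. Moving each vector of $q$ to its nearest point of $\Omega$ gives a set $q'$ with $\mathsf{EMD}(q,q')\le100$. Hence $\mathsf{EMD}(q',z)\le2R$. Give each edge of an optimal matching between $q'$ and $z$ a mass equal to its length divided by $2R$, and put the remaining mass on a diagonal pair. This yields a $\nu$ with $\Phi(\nu)=q'$, so $\mathcal B(q,100)\ne\emptyset$.

For $0\le j\le t$, Alice computes
$$\alpha_j=\min\{\mathrm{KL}(\nu\|\hat\xi_j):\ \nu\in\mathcal B(q,100+2j)\}$$
and a minimizer $\sigma_j$. Note that $\alpha_0\le\ln M$.

**Case 2: $\alpha_t\le\tau$.** By Pinsker's inequality, $\|\sigma_t-\hat\xi_t\|_1\le1/20$. So $\Phi(\hat\xi_t)$ is within $R'=100+2t+R/10$ of $q$, and within $R'+1$ of $x_{i^*}$. Bob sends the data point closest to $\Phi(\hat\xi_t)$ as the new center. Its distance to $q$ is at most $2R'+1\le R/2$, because $R>700t$. The players halve $R$, and $\pi$ is unchanged.

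**Case 3: $\alpha_t>\tau$.** Put $K=\max\{2,(\tau^{-1}\ln M)^{1/t}\}=O((\log s)^{1/t})$. Let $j<t$ be the largest index with $\alpha_j\le K\alpha_{j+1}$. It exists, since otherwise $\alpha_0>K^t\tau\ge\ln M$. By maximality, $\alpha_{j+1}>2^{t-j-1}\tau$.

Alice sends $t-j$ in unary. She then conveys a sample $\mathbf g\sim\sigma_j$ relative to $\hat\xi_j$, using Fact 2(d). Her expected cost is $O(t-j+\alpha_j)=O(K\alpha_{j+1})$ bits. Bob multiplies $\pi(i)$ by $\nu_{i,j+1}(\mathbf g)$ for $i\in I_{j+1}$, sets the other weights to zero, and renormalizes.

By the triangle inequality,
$$\sigma_j\in\mathcal B(q,100+2j)\subset\mathcal B(x_{i^*},101+2j)\subset\mathcal B(q,102+2j).$$
So $i^*\in I_{j+1}$. Write $\nu=\nu_{i^*,j+1}$ and $\xi=\xi_{j+1}$. The first inclusion lets us apply Fact 2(c) to $\sigma_j$. The second shows that $\nu$ is feasible in the definition of $\alpha_{j+1}$. Therefore $\nu(\mathbf g)>0$ almost surely, and
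$$\mathbb E\ln\frac{\nu(\mathbf g)}{\xi(\mathbf g)}=\mathrm{KL}(\sigma_j\|\xi)-\mathrm{KL}(\sigma_j\|\nu)\ge\mathrm{KL}(\nu\|\xi)\ge\alpha_{j+1}-\epsilon.$$
By (6), the normalizing factor is at most $(1+\epsilon)\xi(\mathbf g)$. So the expected gain is at least $\alpha_{j+1}-2\epsilon\ge\alpha_{j+1}/2$.

### 8.4 Proof of Theorem 13

In Cases 1 and 3, conditioned on the past, Alice's expected cost is $O(K)$ times the expected gain. The quantity $\ln\pi(i^*)$ starts at $-\ln n$ and never exceeds $0$. So over any number of rounds, these cases cost $O(K\log n)$ bits in expectation. Case 2 occurs $O(\log s)$ times and costs $O(1)$ bits each time.

Stop and reject if Alice exceeds $100$ times this expected total. With probability at least $0.98$, the protocol ends with a center within distance $700t$ of $q$. Alice knows the center and accepts only in that event, so far queries are always rejected. Each round costs Alice at least one bit and costs Bob at most $\mathrm{poly}(s)\,d\log\Delta$ bits. This gives the bounds on $a$ and $b$.

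For the search tree, let $\omega$ contain all random coins. Create one node for each sequence of bits that Alice may send, and label it with Bob's next message. A terminal node holds the final center as its candidate. A query follows a single path of at most $a+1$ nodes. ∎

Taking $t=\lfloor c/700\rfloor$ gives the upper bound in Theorem 1.
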